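\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{define}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tG}{\widetilde G}
\newcommand{\lin}{\textsf{in}}
\newcommand{\lout}{\textsf{out}}

\title{The scaling window and the hitting time for $k$-regular subgraphs of a random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $k\ge3$ the scaling window for containing a $k$-regular subgraph in $G(n,p)$ has width of order exactly $n^{-3/2}$. For every $k\ge4$ we also show that, with high probability, the random graph process acquires a $k$-regular subgraph at the very step at which its $k$-core becomes non-empty.
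\end{abstract}

\section{Introduction}

Let $G(n,p)$ be the binomial random graph on $[n]=\{1,\ldots,n\}$. Fix $k\ge3$, and let
\[
\mu(n,p)=\Pr[G(n,p)\text{ has a non-empty $k$-regular subgraph}].
\]
Define $p_\eps=p_\eps(n)$ by $\mu(n,p_\eps)=\eps$. For $0<\eps<1/2$, the interval $[p_\eps,p_{1-\eps}]$ is the \emph{scaling window}. The threshold is \emph{sharp} if the window always has width $o(p_{1/2})$. An event holds \emph{with high probability} (whp) if its probability tends to $1$.

Bollob\'as, Kim and Verstra\"ete \cite{BKV} showed that $p_\eps=\Theta(1/n)$ and conjectured that the threshold is sharp. Letzter \cite{Letzter} proved this using Friedgut's theorem \cite{Friedgut}, so the window has width $o(1/n)$. Our main theorem gives its exact order, which corresponds to $\sqrt n$ edges.

\begin{thm}\label{window}
For every $k\ge3$ and $0<\eps<1/2$ we have $p_{1-\eps}-p_\eps=\Theta(n^{-3/2})$.
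\end{thm}

A $k$-regular subgraph lies in the \emph{$k$-core}, the largest subgraph of minimum degree at least $k$. Pittel, Spencer and Wormald \cite{PSW} found the constant $c_k$ such that the $k$-core appears at $p\sim c_k/n$. In \cite{BKV} it is proved that for some $c>c_3$ whp $G(n,c/n)$ has no $3$-regular subgraph, and a similar gap is conjectured for every $k\ge4$. Pretti and Weigt \cite{PW} predicted, by the cavity method, that for $k\ge4$ there is no gap. For large $k$ the threshold was shown to be at most $c_{k+2}/n$ in \cite{PVW} and at most $c_{k+1}/n$ in \cite{CM}; Anastos \cite{Anastos} extended the latter bound to all $k$. Mitsche, Molloy and Pra\l at \cite{MMP} obtained the bound $(c_k+e^{-k/300})/n$ for large $k$.

We confirm the prediction of Pretti and Weigt for all $k\ge4$, in the form of a hitting time theorem. Add the edges of the complete graph one at a time in random order. Let $\tau_{\rm core}$ be the first time at which the $k$-core is non-empty, and let $\tau_{\rm reg}$ be the first time at which there is a $k$-regular subgraph.

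\begin{thm}\label{hitting}
For every $k\ge4$, whp $\tau_{\rm reg}=\tau_{\rm core}$.
\end{thm}

By \cite{BKV} this is false for $k=3$. Janson and Luczak \cite[Theorems 1.3 and 1.4]{JL} proved the following limit laws for the $k$-core, and Theorem \ref{hitting} transfers them to regular subgraphs.

\begin{cor}\label{normal}
Let $k\ge4$. Then $(\tau_{\rm reg}-c_kn/2)/\sqrt n$ has a non-degenerate normal limit. Also, there is $a_k>0$ such that $\mu(n,c_k/n+xn^{-3/2})\to\Phi(a_kx)$ for all real $x$, where $\Phi$ is the standard normal distribution function.
\end{cor}

The case $k=3$ of Theorem \ref{window} needs a separate argument. That argument does not locate the window or give a limit law inside it.

\subsection{The Structure of the Paper}
Section \ref{pre} outlines both proofs and contains the main lemmas. Theorem \ref{hitting} is proved in Section \ref{sec:hit}, and Theorem \ref{window} in Section \ref{sec:window}.

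\section{Preliminaries}\label{pre}

For $k\ge4$, a vertex of degree $k$ in the core must have all or none of its edges in the regular subgraph. We put such vertices into the subgraph one at a time and follow all forced consequences, in the manner of Karp and Sipser \cite{KS} (see also \cite{Anastos}). This propagation starts out critical, but it then becomes subcritical and stays so. What remains is a factor problem, which we solve with Tutte's theorem, as was done for matchings in \cite{FP} and for $k$-factors in \cite{PVW,CM,MMP}. The first core is not uniformly distributed given its degrees, and we deal with this by running the graph process backwards.

For $k=3$ we fix $p$, add vertices one at a time, and apply the Efron--Stein inequality to the hitting time. This follows the recent approach to the window of random $k$-SAT through the variance of a hitting time \cite{Carenini,OpenAI}; see \cite{Gamarnik} for an exposition. We must show that deleting one vertex causes a delay with bounded second moment. As in \cite{Letzter}, we study subgraphs in which a few vertices lack one edge, and we trade such a vertex for its neighbours. This gives a recursion which has no suitable solution, because the threshold lies strictly above $c_3/n$.

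Write $\pi_j(x)=e^{-x}x^j/j!$ and $\psi_j=\sum_{i\ge j}\pi_i$, and put
\begin{equation}\label{ell}
\ell(x)=\frac{x\pi_{k-2}(x)}{\psi_{k-1}(x)}=(k-1)\Big(1+\frac xk+\frac{x^2}{k(k+1)}+\cdots\Big)^{-1}.
\end{equation}
Then $\ell'<0$, and $x/\psi_{k-1}(x)$ has logarithmic derivative $(1-\ell(x))/x$. The minimum of $x/\psi_{k-1}(x)$ is $c_k$, and it is attained at the point $\lambda_k$ where $\ell=1$. By \cite{PSW}, whp the first non-empty core has $(\psi_k(\lambda_k)+o(1))n$ vertices, and at any fixed average degree above $c_k$ the core is larger than this by $\Omega(n)$.

We write \emph{wvhp} for ``with probability $1-O(n^{-C})$ for every $C$''. A degree sequence on at most $n$ vertices is \emph{tame} if $\max d(x)\le\log n$ and $\sum_x2^{d(x)}=O(n)$. We use the configuration model, in which half-edges are paired uniformly at random.

\subsection{Main Lemmas for $k\ge4$}

Suppose that half-edges are gradually labelled \lin\ or \lout. A vertex is in \emph{state} $(i,j)$ if it has $i$ half-edges labelled \lin\ and $j$ unlabelled ones. Let $N_{ij}$ be the number of such vertices.

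\begin{lemma}\label{poisson}
Fix a tame degree sequence and a set of states $\cT=\{(i,j):i\le i_1,\ i+j\ge j_1\}$. Consider $O(n)$ trials, each with a label and a number $q=O(1/n)$ determined by the past. A trial \emph{hits} at most one unlabelled half-edge and gives it its label. Vertices with state in $\cT$ receive labels only in this way, and the conditional probabilities that their unlabelled half-edges are hit differ from $q$ by at most $n^{-1+o(1)}$ in total.

Start with bounded $u,w\ge0$. At each trial decrease $w$ by $qw$, and if the label is \lin\ add this amount to $u$. Then wvhp $\sum_{\cT}|N_{ij}-n\pi_i(u)\pi_j(w)|$ never exceeds its initial value by more than $n^{1/2+o(1)}$.
\end{lemma}

\begin{proof}
States with $j>\log n$ are negligible. Let $E_t$ be the vector of the other differences after $t$ trials. Put $(\mathcal LN)_{ij}=(j+1)N_{i',j+1}-jN_{ij}$, where $i'=i-1$ for the label \lin\ and $i'=i$ for the label \lout. The expected change of $N$ is $q\mathcal LN$, and $n\pi_i(u)\pi_j(w)$ satisfies the same equation, in both cases up to an error $n^{-1+o(1)}$ in $\ell^1$. Hence, up to such an error,
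\[
E_{t+1}=(1+q\mathcal L)E_t+S_{t+1}-S_t ,
\]
where $S_t$ is a martingale starting at $0$. By Azuma's inequality, wvhp $\|S_t\|_1\le n^{1/2+o(1)}$ for all $t$. Since $1+q\mathcal L$ is a contraction of $\ell^1$,
\[
\|E_{t+1}-S_{t+1}\|_1\le\|E_t-S_t\|_1+2q\log n\,\|S_t\|_1+n^{-1+o(1)}.
\]
Sum over $t$.
\end{proof}

Here and in Section \ref{sec:hit} let $c=c_k$, $\lambda=\lambda_k$, $m=k-1$, $g=c\pi_m$ and $g^*=\max g=g(m)$. Given $u\ge0$ and $w>0$, put
\[
s=u+w,\qquad v=\lambda-s,\qquad \bar g=\frac1w\int_u^sg,\qquad y=m\bar g-(m-1).
\]
The next lemma describes a region in which the propagation will be subcritical.

\begin{lemma}\label{region}
Let $k\ge4$. There are $u^*,\eta>0$ and a positive step function $\zeta$ on $[0,u^*]$ such that, with $\beta(u)=\int_0^u\frac{g(x)}{x\zeta(x)}dx$, the following hold.
\begin{enumerate}
\item[(i)] $u\zeta(u)>1$ for $u$ near $u^*$.
\item[(ii)] $\sqrt{g(u)g^*}\le(\zeta(u)-\eta)u$ on $[0,u^*]$.
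\item[(iii)] If $0\le u\le u^*$ and $0\le v\le\beta(u)+\eta u$, then $w\ge\eta$ and $y\ge u\zeta(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F=w(y-u\zeta(u))$. Since $F$ is Lipschitz in $v$, for (iii) it suffices to show that $w=\Omega(1)$ and $F\ge\Omega(u)$ when $v\le\beta(u)$. From $c\psi_m(\lambda)=\lambda$ and $\ell(\lambda)=1$ we get $m\int_0^\lambda g=(m-1)\lambda$. Therefore
\[
wy=(m-1)u-mc\psi_{m+1}(u)-\int_s^\lambda(mg-m+1).
\]
Suppose that $\zeta$ is constant on $[0,u_1]$, where $u_1\le m-2$. On this interval $\beta=c\psi_m/(m\zeta)$, and $\psi_j(u)/u^2$ is increasing for $j\ge m$. As $w\le\lambda-u$, we have $F\ge\Omega(u)$ there provided that
\begin{equation}\label{first}
\zeta\lambda<m-1\qquad\text{and}\qquad mc\psi_{m+1}(u_1)+(mg^*-m+1)\beta(u_1)\le\zeta u_1^2 .
\end{equation}

\emph{The case $m\ge4$.} Take $\zeta=0.6$ and $u^*=u_1=1.7$. The series in \eqref{ell} equals $m$ at $x=\lambda$. At $x=m-1$ it is less than $(m+1)/2$, so $\lambda>m-1$. At $x=\frac53(m-1)$ it exceeds $m$. Indeed, for $m\ge10$ its first $m$ terms are at least $1$ by the AM--GM inequality. Moreover, this value increases with $m$, and it exceeds $4,5,7,9$ for $m=4,5,6,8$. This proves the first inequality in \eqref{first}.

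For $m=4$ we have $c\le5/\psi_4(5)<6.81$ and $g^*<1.34$. So the left side of the second inequality is below $1.5$, while $\zeta u_1^2=1.734$. Also $g(1.7)g^*<0.6$. For $m\ge5$ we have $c\le m/\psi_m(m)\le2m$ and $g^*<0.8\sqrt m$. The same two quantities are then at most
\[
2m^2\psi_{m+1}(1.7)+\tfrac83m^{3/2}\psi_m(1.7)<1.3\qquad\text{and}\qquad1.6m^{3/2}\pi_m(1.7)<0.4,
\]
since both expressions decrease in $m$. As $g(u)/u^2$ increases on $[0,2]$, (ii) follows. Finally $\beta(1.7)<0.32$, so $w>0.9$.

\emph{The case $m=3$.} Here $\lambda=3.38363\ldots$, $c=5.14940\ldots$ and $g^*=1.15368\ldots$. Let $u_0=0$ and $u^*=1.8$, and let $\zeta=\zeta_i$ on $(u_{i-1},u_i]$ as in the table, where $J(x)=x-c\psi_4(x)$.
\[
\begin{array}{c|ccccccc}
i&u_i&\zeta_i&s_i&J(u_i)&J(s_i)&F_i&B_i\\\hline
1&0.5&0.590&3.341&0.49098&1.13344& &0.301\\
2&1.0&0.620&3.159&0.90222&1.15927&0.032&0.365\\
3&1.3&0.615&2.984&1.07808&1.18591&0.014&0.365\\
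4&1.5&0.595&2.845&1.16198&1.20703&0.009&0.351\\
5&1.6&0.585&2.770&1.19416&1.21799&0.003&0.332\\
6&1.7&0.570&2.691&1.22013&1.22896&0.004&0.320\\
7&1.8&0.556&2.609&1.24022&1.23948&0.0015&0.308
\end{array}
\]
The number $s_i$ is $\lambda-\beta(u_i)$ rounded down, where $\beta(u_i)-\beta(u_{i-1})=c(\psi_3(u_i)-\psi_3(u_{i-1}))/(3\zeta_i)$. In particular $w>0.8$. On the $i$th interval $g(u)g^*/u^2\le0.9902ue^{-u}\le B_i<\zeta_i^2$, which gives (ii). On the first interval \eqref{first} holds, as $0.59\lambda<2$ and $0.09<0.1475$.

On a later interval,
\[
F=(s-u)(1-\zeta_iu)-3(J(s)-J(u)).
\]
This increases in $s\in[2.6,\lambda]$, where $g>1.1$. Since $\beta$ is convex on the interval, it is enough to show that $F>0$ on the segment from $(u_{i-1},s_{i-1})$ to $(u_i,s_i)$. At both ends $F\ge F_i$. The segment has slope $-\sigma$, where $\sigma\le0.82$, and $\sigma<0.37$ for $i=2$. Along it
\[
F''=2\zeta_i(1+\sigma)+3\sigma^2g'(s)-3g'(u)\le1,
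\]
because $g'\ge0.32$ on $[0.5,1]$, $g'\ge0.55$ on $[1,1.8]$, $g'\le0.18$ on $[2.6,3]$ and $g'\le0$ beyond $3$. Hence $F\ge F_i-(u_i-u_{i-1})^2/8>0$.
\end{proof}

\subsection{Main Lemmas for $k=3$}\label{pre3}

In this subsection $k=3$ and $np\to c$, where now $c>c_3$. The map $\rho\mapsto\psi_2(c\rho)$ has two positive fixed points $\rho_-<\rho_+$. Its iterates tend to $0$ from below $\rho_-$, and to $\rho_+$ from above $\rho_-$. Put $\lambda_\pm=c\rho_\pm$, so that $\lambda_-<\lambda_3<\lambda_+$.

We use the following standard facts. Wvhp the maximum degree of $G(n,p)$ is at most $\log n$, any $o(n)$ vertices meet $o(n)$ edges, and the frequencies of balls of fixed radius are within $o(1)$ of those of the Poisson branching process.

The first lemma says that an almost cubic subgraph cannot lie inside a ``core'' corresponding to the smaller fixed point. An \emph{arrow} is an ordered pair $x\to v$ of adjacent vertices. Condition (ii) below is the Warning Propagation description of cores; see \cite{CCKS}.

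\begin{lemma}\label{unstable}
Fix $\eps_0>0$ and the rates in the $o(\cdot)$ terms below. Wvhp $G(n,p)$ has no set of arrows and subgraph $H$ such that
\begin{enumerate}
\item[(i)] for all $d,d'$, the proportion of vertices with $d$ incoming arrows and $d'$ further neighbours is $\pi_d(\lambda_-)\pi_{d'}(c-\lambda_-)+o(1)$;
\item[(ii)] for all but $o(n)$ adjacent pairs, $x\to v$ if and only if $x'\to x$ for at least two $x'\ne v$;
\item[(iii)] $H$ has at least $\eps_0n$ edges, each with arrows in both directions, and all but $o(n)$ vertices have degree $0$ or $3$ in $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on the number of edges, $M/2=(c/2+o(1))n$. Pass to the multigraph with independent edges, at the cost of a constant factor, and condition on its degrees. We then have a uniform pairing.

The \emph{type} of a half-edge records whether it carries an incoming arrow and whether it carries an outgoing one. Let $h$ be the binary entropy of $\rho_-$. The incoming arrows can be chosen in at most $e^{Mh+o(n)}$ ways, and then by (ii) the outgoing ones in $e^{o(n)}$ ways. By (i), (ii) and $\psi_2(\lambda_-)=\rho_-$, the two coordinates of the type of a random half-edge are asymptotically independent with mean $\rho_-$. By Stirling's formula the pairing respects the types with probability $e^{-Mh+o(n)}$. Given this, the edges with two arrows form a uniform pairing $K$, which has $(\pi_d(\lambda_-)+o(1))n$ vertices of each degree $d\ge3$ and $o(n)$ vertices of degree $1$ or $2$.

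So it suffices to show that $K$ contains a subgraph as in (iii) with probability $e^{-\Omega(n)}$. The minimum of $\sum_x{\rm dist}(d_H(x),\{0,3\})$ over subgraphs with at least $\eps_0n$ edges changes by $O(1)$ under a switching. It is therefore exponentially concentrated, and it is enough to show that whp there is no such $H$.

The vertices of degree $3$ in $K$ induce a uniform pairing $K_3$, given its degrees. Their limiting distribution is ${\rm Bin}(3,\ell(\lambda_-)/2)$, which is supercritical as $\ell(\lambda_-)>1$. By \cite[Theorem 2]{BR}, the proportions of vertices in the largest component $\cC$, in the second largest component, and in components of any fixed size are exponentially concentrated about their branching process values. Apply this also after removing any $o(n)$ half-edges, and take a union bound over the $e^{o(n)}$ choices. We find that whp deleting $o(n)$ edges from $\cC$ always leaves a component with $|\cC|-o(n)$ vertices. Consequently, with $o(n)$ exceptions, either all the vertices of $\cC$ have all their edges in $H$, or all have none.

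Call a directed edge \emph{long} if it continues into a path of $l$ vertices of degree $3$, where $l$ is a large constant. In the branching process of $K$ this has probability at least some $\sigma>0$ that does not depend on $l$. All but $o_l(1)n$ long edges lead into $\cC$. So $\Omega(n)$ vertices of degree $4$ have four neighbours in $\cC$, and this excludes the first alternative.

In the second alternative, fix $r$. All but $o_l(1)n$ directed edges of $H$ start a binary tree of depth $r$ none of whose last edges is long. The proportion of such directed edges in $K$ is at most $z_r+o(1)$, where $z_0=1-\sigma$ and $z_{i+1}=\psi_2(\lambda_-z_i)/\psi_2(\lambda_-)$. Since $\psi_2(x)/x$ is strictly increasing on $(0,\lambda_3]$, we have $z_r\to0$. Taking first $r$ and then $l$ large contradicts $e(H)\ge\eps_0n$.
\end{proof}

The following notion is from \cite{Letzter}.

\begin{define}
A vertex set $I$ is \emph{critical} in $G$ if $G$ has a non-empty subgraph in which the vertices of $I$ have degree $2$ and all the other vertices have degree $3$. Such a subgraph is a \emph{witness} for $I$.
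\end{define}

Let $\mathbb G$ be the random graph on $\mathbb N$ with edge probability $p$, and let $G_t$ be its restriction to $[t]$. Put $W=\lfloor n^{0.6}\rfloor$ and $\cW=\{n-W,\ldots,n+W-1\}$. The \emph{clipped hitting time} of an increasing property is the first $t\in\cW$ at which $G_t$ has the property, or $n+W$ if there is no such $t$. Let $T(I)$ be the clipped hitting time of ``$I$ is critical''.

\begin{lemma}\label{absorb}
Fix a finite set $I\ne\emptyset$ and $\eps>0$. Call a graph \emph{flexible} if $I$ is critical and $I\cup\{x\}$ is critical for at least $(\rho_+-\eps)n$ vertices $x\notin I$. Let $T'$ be the clipped hitting time of flexibility. Then $\Ex(T'-T(I))^2=O(1)$.
\end{lemma}

\begin{proof}
Let $D=T'-T(I)$, and suppose that $\Ex D^2\to\infty$ along a subsequence.

\emph{Step 1: a stationary measure.} For a graph $G$ on $[t]$, $t\in\cW$, in which $I$ is critical but which is not flexible, let $\phi(G)=\Ex[T'-t\mid G_t=G]$. For all other graphs let $\phi=0$. Define a probability measure by
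\[
\nu(G)=\Pr[G_t=G]\,\phi(G)/Z,\qquad Z=\Ex\tbinom{D+1}2 .
\]
Along every path $\phi(G_t)$ vanishes before $T(I)$ and is non-increasing afterwards. Hence $\Ex\sum_t|\phi(G_{t+1})-\phi(G_t)|\le2\Ex D=o(Z)$. So adding a new vertex changes $\nu$ by $o(1)$ in total variation. Also, $\nu$ is invariant under permutations fixing $I$.

From now on $G\sim\nu$, and a \emph{Poisson list} consists of ${\rm Po}(c)$ independent uniform vertices. Up to relabelling and an error $o(1)$ in total variation, we have:
\begin{itemize}
\item[$(*)$] if $v$ is a random vertex, then $G-v$ has law $\nu$, and the neighbours of $v$ form an independent Poisson list.
\end{itemize}
An event which has probability $O(n^{-2})$ for every $G_t$ has $\nu$-probability $O(W^2/n^2)=o(1)$. The expected number of witnesses for $I$ in $G_t$ with $a$ further vertices is at most $(C(a+1)/n)^{a/2+|I|}$, and every witness has $a/2+|I|\ge3$. So for some $\eps_0>0$, whp all witnesses in $G$ have at least $2\eps_0n$ edges.

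\emph{Step 2: absorbed sets are closed under taking subsets.} Say that $J$ is \emph{absorbed} if $I\cup J$ is critical. Let $J$ be a random set of fixed size. By $(*)$ and monotonicity, whp $J$ is absorbed in $G$ only if it is absorbed in $G-v$. Now $v$ has degree $3$ with probability bounded away from $0$. It follows that, for random $x_1,x_2,x_3$, whp $J\cup\{x_1,x_2,x_3\}$ is absorbed only if $J$ is.

Next suppose that $J\cup\{x\}$ is absorbed, where $x$ is random. Delete $x$ from the witness, and then delete one of its two neighbours. Whp this shows that $J$ together with three further vertices is absorbed in the remaining graph. By $(*)$, used twice, the possible triples are random triples, and their number is bounded in probability. So whp $J\cup\{x\}$ is absorbed only if $J$ is.

\emph{Step 3: pinning.} We use a version of the pinning technique; compare \cite{Montanari,CP}. Let $H$ be a uniformly random witness for $I$. Let $v_1,v_2,\ldots$ be the vertices of $G$ from the last one backwards, and put $G^r=G-\{v_1,\ldots,v_r\}$. Let $N_i$ list the neighbours of $v_i$ in random order, and let $Y_i$ be $N_i$ with the edges of $H$ marked. Put $\tG^i=(G^{r+i},Y_1,\ldots,Y_b)$.

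We claim that $b\ll r$ can be chosen, growing as slowly as we like, so that for all fixed $i,j$ the following hold up to $o(1)$ in expected total variation.
\begin{itemize}
\item[(A)] Given $\tG^i$, the variables $Y_{b+1},\ldots,Y_{b+j}$ are independent and identically distributed, and $N_{b+1}$ is a Poisson list.
\item[(B)] $Y_{b+1}$ has the same conditional law given $\tG^i$ as given $\tG^{i+1}$.
\end{itemize}

Fix $j\ll b_0\ll r_0$ and put $R=3r_0$. By $(*)$ we may take $N_1,\ldots,N_R$ to be independent Poisson lists in $G^R$. The $Y_i$ are exchangeable. With $\mathsf H$ denoting entropy, let
\[
h(b,r)=\mathsf H(Y_{b+1}\mid G^r,Y_1,\ldots,Y_b)-\mathsf H(N_{b+1}\mid G^R).
\]
This is non-increasing in $b$ and non-decreasing in $r$. It is at most a constant $C$ which bounds the entropy of the marks at one vertex. Also $\sum_{b<r}h(b,r)\ge0$, so $h(b,r)\ge-C$ for $b\le r/2$. By averaging, there are $b\le b_0$ and $r\in[r_0,2r_0]$ with $h(b,r+j+1)-h(b+j,r)=O(j/b_0)$. For $i,l\le j$, this bounds the mutual information between $Y_{b+l+1}$ and $(Y_{b+1},\ldots,Y_{b+l})$ given $\tG^i$. It also bounds the mutual information between $Y_{b+1}$ and $\tG^i$ given $\tG^{i+1}$. Finally, since the lists are independent, $N_{b+1}$ and $(Y_1,\ldots,Y_b)$ have mutual information at most $Cb/(r-b)$ given $G^{r+i}$. Pinsker's inequality and a diagonal argument prove the claim.

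By (A) and exchangeability, $(*)$ extends as follows: deleting a random vertex from $\tG^i$ gives a copy of $\tG^{i+1}$ and an independent Poisson list.

\emph{Step 4: a set of absorbing vertices.} A \emph{rule} $A$ assigns a vertex set $A(\tG^i)$ to each $\tG^i$, in a way that commutes with relabelling. Its \emph{density} is the random variable $|A(\tG^0)|/n$. We call a rule
\begin{itemize}
\item \emph{stable} if whp $A(\tG^i)$ and $A(\tG^i-v)$ differ in $o(n)$ vertices;
\item \emph{covering} if whp all the $H$-neighbours of $v$ lie in $A(\tG^i-v)$;
\item \emph{absorbing} if a random $j$-set whp is absorbed in $G^{r+i}$ or is not contained in $A(\tG^i)$.
\end{itemize}
Here $v$ is a random vertex, and $i,j$ are arbitrary but fixed.

Let $\alpha_i(x)$ be the probability that the first edge at $v_{b+1}$ is in $H$, given $\tG^i$ and given that this edge leads to $x$. By (A) and (B), $\Ex|\alpha_i(x)-\alpha_0(x)|=o(1)$ for a random $x$. Let $\delta\to0$ so slowly that each of the errors above is $o(\delta^j)$ for every fixed $j$. By the pigeonhole principle we can also arrange that $\Pr[\delta/2\le\alpha_0(x)\le2\delta]=o(1)$. Then
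\[
A(\tG^i)=\{x:\alpha_i(x)>\delta\}
\]
is stable. It is covering by exchangeability, because the first edge at $v_{b+1}$ is in $H$ and leads outside $A$ with probability at most $\delta$.

To see that $A$ is absorbing, let $x_1,\ldots,x_j$ be the first neighbours of $v_{b+1},\ldots,v_{b+j}$. Let $\mathcal E$ be the event that they all lie in $A(\tG^i)$ but do not form an absorbed set. By (A), with probability at least $\delta^j\Pr[\mathcal E]-o(\delta^j)$ the event $\mathcal E$ holds and all $j$ first edges are in $H$. But whp the set of all $H$-neighbours of $v_1,\ldots,v_{r+i}$ is absorbed in $G^{r+i}$. By Step 2 so are all its subsets, provided that $r$ grows slowly enough. Hence $\Pr[\mathcal E]=o(1)$.

\emph{Step 5: the density.} For a stable rule $B$ of density $\rho$, draw an arrow $x\to v$ if $x$ is a neighbour of $v$ lying in $B(\tG^i-v)$. Delete two random vertices, and use stability and Chebyshev's inequality. This shows that whp the proportion of vertices with $d$ incoming arrows and $d'$ further neighbours is
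\begin{equation}\label{stars}
\pi_d(c\rho)\pi_{d'}(c-c\rho)+o(1).
\end{equation}
Let $\Psi B$ be the rule which selects the vertices with at least two incoming arrows. It has density $\psi_2(c\rho)+o(1)$.

The neighbours of a random vertex $x$ are independent random vertices of $\tG^i-x$. So whp their membership in $B$ is unaffected by deleting a random vertex, or by deleting another neighbour of $x$. This shows that $\Psi B$ is stable. It also shows that, with $o(n)$ exceptions,
\begin{equation}\label{wp}
x\to v\text{ for }\Psi B\quad\Longleftrightarrow\quad x'\to x\text{ for $B$, for at least two }x'\ne v .
\end{equation}
In particular, if $B$ is covering then so is $\Psi B$. If $B$ is absorbing then so is $\Psi B$. Indeed, delete $j$ random vertices. If each has two neighbours in $B$, then whp these $2j$ neighbours are absorbed, and we can put the $j$ vertices back with two edges each.

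A stable covering rule $B$ whp has density at least $\rho_--o(1)$. Otherwise a fixed iterate $\Psi^lB$ would have too few arrows to cover $H$. A stable absorbing rule $B$ whp has density at most $\rho_-+o(1)$. Otherwise a fixed iterate would have density above $\rho_+-\eps/2$, and $G$ would be flexible.

Therefore $A$ and $\Psi A$ have density $\rho_-+o(1)$. So does $A\cap\Psi A$, as it is stable and covering. Thus $A$ and $\Psi A$ have the same arrows, with $o(n)$ exceptions. By \eqref{stars} and \eqref{wp}, whp the arrows of $A$ in $G^r$ satisfy (i) and (ii) of Lemma \ref{unstable}. After removing $o(n)$ edges, $H$ satisfies (iii). Since the law of $G^r$ is within $o(1)$ of $\nu$, this contradicts that lemma.
\end{proof}

\section{Proof of the hitting time theorem}\label{sec:hit}

In this section $k\ge4$, $c=c_k$ and $\lambda=\lambda_k$. We deduce Theorem \ref{hitting} from the following statement.

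\begin{prop}\label{core}
Fix a tame degree sequence with minimum degree at least $k$ and with $n_d$ vertices of degree $d$. Fix a set $X$ of disjoint pairs of half-edges. Suppose that
\begin{enumerate}
\item[(a)] $\sum_{d\ge k}|n_d-n\pi_d(\lambda)|=O(n^{2/3})$ and $|X|=O(n^{2/3})$;
\item[(b)] the vertices of degree $k$ that meet $X$ have $O(n^{0.41})$ half-edges outside $X$;
\item[(c)] for $1\le i\le4$, only $O(n^{1-0.3i})$ vertices of degree above $k$ have at least $i$ half-edges in $X$.
\end{enumerate}
If the other half-edges are paired uniformly at random, then whp the resulting multigraph has a $k$-regular subgraph.
\end{prop}

\subsection{The first core}

\begin{proof}[Proof of Theorem \ref{hitting}]
Take $\lceil cn\rceil$ independent uniform ordered pairs of vertices as edges. The resulting multigraph is simple with probability bounded away from $0$, and in that case it is the beginning of the random graph process. So it suffices to show that with probability $o(1)$ it is simple and its first core has no $k$-regular subgraph. Whp its degrees are tame, with counts within $n^{1/2+o(1)}$ of the Poisson values. Given the degrees, it is a uniform pairing with its edges in random order.

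We generate the cores in reverse order, revealing edges as they are removed. A half-edge is \emph{pending} if its vertex currently has degree less than $k$. Let $Q$ be the number of pending half-edges and $M$ the number of all remaining half-edges. If $Q>0$, a step removes a pending half-edge and its partner. If $Q=0$, the remaining edges form a core $K$; we then remove a uniformly random edge and say that a new \emph{cascade} starts. The last cascade starts from the first core of the process.

Apply Lemma \ref{poisson} with every label \lout. While $w\ge\lambda/2$, the number of vertices of degree $d\ge k$ is $N_d=n\pi_d(w)+O(n^{1/2+o(1)})$. By \cite{PSW} we may assume that the first cascade starts at $w>\lambda+\delta$, for a small constant $\delta$, and that the last starts at $w=\lambda+o(1)$. Each step decreases $w$ by $\Theta(1/n)$ and changes $Q$ by $O(1)$. When $Q>0$, the conditional drift is
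\[
\Ex\,\Delta Q=-1+\frac{k(k-1)N_k-Q+1}{M-1}=\ell(w)-1-\Theta(Q/n)+O(n^{-0.49}).
\]
When $Q=0$, the drift is $\Omega(1)$. We now argue with martingales, as in \cite{NP}. Azuma's inequality, applied within each cascade, shows that wvhp
\begin{equation}\label{queue}
Q=O\big(n(\lambda-w)_+^2+n^{0.4}\big)\qquad\text{while }|w-\lambda|\le\delta .
\end{equation}

Let $A$ be large, and let $An^{-1/3}\le x\le\delta$. A cascade which runs from $w=\lambda+x$ to $w=\lambda$ has total drift $-\Omega(x^2n)$. By \eqref{queue}, the total drift from $w=\lambda$ to $w=\lambda-x$ is $\Omega(x^2n)$. The martingale part of $Q$ has variance $O(xn)$ over the period $|w-\lambda|\le x$. Apply Kolmogorov's inequality for dyadic values of $x$. With probability $1-O(A^{-3})-o(1)$, the last cascade starts in the period $|w-\lambda|\le An^{-1/3}$. We consider only cascades which start in this period.

In each cascade give priority to the pending half-edges of vertices that have degree exactly $k$ in $K$. The \emph{first stage} lasts as long as there are such half-edges. Call the cascade \emph{long} if its first stage has at least $\gamma n^{2/3}$ steps, where $\gamma$ is small. If it is not long, let $Y$ be the value of $Q$ at the end of the first stage. These $Y$ half-edges belong to vertices that were hit at least twice in the cascade. Summing over all such cascades,
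\[
\Ex\sum Y=O(An^{2/3}\cdot\gamma n^{-1/3}).
\]
During the next $n^{2/3}$ steps, while $Q>0$, its drift is at most $O(An^{-1/3})$ and $\Ex(\Delta Q)^2=\Omega(1)$. Let $\theta=CAn^{-1/3}$ with $C$ large. Then $1-e^{-\theta Q}$ has drift at most $-\Omega(\theta^2)$ while $0<Q\le1/\theta$. By optional stopping, $Q$ fails to return to $0$ in these steps with probability $O_A(Yn^{-1/3})$. Hence the last cascade is long with probability $1-O(A^{-3})-O_A(\gamma)-o(1)$.

There are only $O(A/\gamma)$ long cascades. Stop when one of them has made $\gamma n^{2/3}$ steps, and let $X$ be the set of edges that it has removed. The rest of its core $K$ is then a uniform pairing. Condition (a) holds, and (b) follows from \eqref{queue}. In $O(n^{2/3})$ steps a vertex is hit $i$ times with probability at most $n^{-i/3+o(1)}$, so whp (c) holds as well. By Proposition \ref{core}, whp each of these boundedly many cores has a $k$-regular subgraph. Now let $\gamma\to0$ and then $A\to\infty$.
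\end{proof}

\subsection{Eliminating the vertices of degree $k$}

We turn to the proof of Proposition \ref{core}. Let $L=\lfloor\log\log n\rfloor$, so that balls of radius $2L$ have $n^{o(1)}$ vertices. Call a cycle \emph{short} if it has length at most $L$ and is not contained in $X$. A given vertex lies on a short cycle with probability $n^{-1+o(1)}$, and on two short cycles avoiding $X$ with probability $n^{-2+o(1)}$. So whp there are $n^{o(1)}$ short cycles, and they share no vertices with each other or with $X$. Reveal them and add them to $X$. This preserves (a)--(c).

The rest of the pairing is now uniform subject to creating no further cycle of length at most $L$. Suppose that any further pairs have been revealed and that $M$ half-edges remain unpaired. A pair can be switched with any unrevealed pair at distance more than $L$ from it. Hence
\begin{equation}\label{switch}
\text{two given half-edges are paired with probability at most }1/(M-n^{o(1)}).
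\end{equation}
In particular, revealing a partner is a trial as in Lemma \ref{poisson}, with $q=1/(M-1)$, as long as $M=\Omega(n)$.

\paragraph{The procedure.}
Label the half-edges of $X$ \lin. Let $\cT=\{(i,j):i\le k-1,\ i+j\ge k+1\}$. A vertex is \emph{live} if its state is in $\cT$ or is $(0,k)$. As soon as a vertex is not live, we label all its remaining half-edges: \lout\ if $i\in\{0,k\}$, and \lin\ otherwise. In the latter case $i+j=k$, so the vertex always ends with $0$ or $k$ labels \lin. Labelled but unpaired half-edges are \emph{pending}.

A step takes a pending half-edge, one labelled \lout\ if possible, and reveals its partner. If the partner is unlabelled, it receives the same label. If it has the opposite label, there is a \emph{clash}. When nothing is pending, we start a new \emph{round} by labelling \lin\ all the half-edges of some vertex in state $(0,k)$. If there is no such vertex, the procedure ends.

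Let $P_{\rm in}$ and $P_{\rm out}$ be the numbers of pending half-edges with each label. Let $u,w$ evolve as in Lemma \ref{poisson}, starting from $(0,\lambda)$.

\begin{claim}\label{phase}
Whp the procedure ends without a clash, with $w\ge\eta$ and with $\sum_\cT|N_{ij}-n\pi_i(u)\pi_j(w)|=O(n^{2/3})$.
\end{claim}

\begin{proof}
Put $\xi=n^{-0.33}$ and $j_0=n^{0.74}$, and at step $j$ write $t=j/n$. Stop at the first clash, or when the conclusion of Lemma \ref{poisson} fails, or when one of the following fails:
\begin{enumerate}
\item[(P1)] no label \lout\ is created in the first $j_0$ steps;
\item[(P2)] $P_{\rm in}+P_{\rm out}\le n^{0.43}$;
\item[(P3)] $v\le\beta(u)+n^{-0.3}$.
\end{enumerate}
All the estimates below refer to the stopped process.

\emph{Drifts.} A step multiplies $w^2/M$ by $1+O(n^{-2})$, so $M=nw^2/c+O(\xi n)$. Also
\begin{equation}\label{free}
\sum_\cT jN_{ij}=nw(\psi_k(s)-\psi_k(u))+O(\xi n)=nw^2\bar g/c+O(\xi n).
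\end{equation}
Thus $kN_{0k}\le(1-\bar g)M+O(\xi n)$. The expected number of new pending half-edges with the same label as the step is therefore at most
\begin{equation}\label{same}
k(k-1)N_{0k}/M+O(\xi)\le1-y+O(\xi).
\end{equation}
An \lin-step creates pending half-edges labelled \lout\ by hitting a vertex with $i=k-1$. An \lout-step creates pending half-edges labelled \lin\ by hitting a state $(i,k+1-i)$ with $i\ge1$. Up to $O(\xi)$, the expected numbers are, respectively,
\[
a=g(u)\qquad\text{and}\qquad b=c\sum_{i=1}^{m}\pi_i(u)\pi_{m-i}(w)=g(s)\big(1-(w/s)^m\big).
\]

By (P1) and (P3) we have $v\le\beta(u)+\eta u$. By \eqref{same} we have $y\le1+O(\xi)$. So Lemma \ref{region} shows that $u$ never reaches $u^*$, that $w\ge\eta$, and that $y\ge u\zeta(u)\ge\sqrt{ab}+\eta u$. Moreover $u=\Theta(t)$, because $u+v=\Theta(t)$ and $v=O(u)$.

The functions $a/u$ and $b/u$ are smooth and bounded. For a small constant $\eta'>0$, put
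\[
\kappa=\sqrt{\frac{b/u+\eta'}{a/u+\eta'}},\qquad Q=P_{\rm in}+\kappa P_{\rm out}.
\]
Then $\kappa=\Theta(1)$, and $\kappa$ changes by $O(1/n)$ in a step. Both $\kappa a$ and $b/\kappa$ are at most $y-\eta u/2$. Hence, within a round, $Q$ has drift at most $-\Omega(t)+O(\xi)$. By tameness its increments have a bounded exponential moment.

For $j\ge j_0$, the drift summed over steps $i+1,\ldots,j$ is at most $-\Omega(t(j-i))$. We bound $\Ex e^{\theta Q_j}$, with $\theta$ a small multiple of $t$, and sum over the starting time $i$ of the current round. This gives, for some $\gamma>0$,
\begin{equation}\label{tail}
\Pr[Q_j\ge x\text{ and the current round has lasted at least $r$ steps}]=O(t^{-2}e^{-\gamma tx-\gamma t^2r}).
\end{equation}
The initial round is included: it starts with $Q=O(n^{0.41})$, and $tn^{0.41}=o(t^2j)$.

\emph{The stopping conditions.} To violate (P1), a vertex of degree above $k$ must collect at least four labels \lin. By (c), this has probability at most $\sum_{i\le4}n^{1-0.3i-0.26(4-i)+o(1)}=o(1)$.

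Up to step $j_0$, Azuma's inequality gives $Q=O(n^{0.41}+\xi j_0)=O(n^{0.41})$ wvhp. After that step, (P2) follows from \eqref{tail}.

For (P3), give each step $j>j_0$ the weight $\omega=qw/(u\zeta(u))=O(1/j)$. The drift of $P_{\rm out}$ is at most $g(u)+O(\xi)$ in an \lin-step, where $\Delta u=qw$. It is at most $-u\zeta(u)+O(\xi)$ in an \lout-step, where $\Delta v=qw$. So, by Azuma's inequality, wvhp at all times
\[
\sum\omega\,\Delta P_{\rm out}\le\beta(u)-v+O(\xi\log n).
\]
The weights have total variation $O(1/j_0)$. Summation by parts and (P2) show that the left side is $O(n^{-0.31})$ in absolute value. This gives (P3).

\emph{Clashes.} A clash can occur only in an \lout-step, and there it has conditional probability $O(Q/n)$. Let $j\ge j_0$. Since $\beta(u)=O(u^3)$, (P3) implies that there are $O(nt^{1.1})$ \lout-steps between steps $j$ and $2j$. Split according to whether $Q\le t^{-1.05}$, and use \eqref{tail}. A clash in this range then has probability $O(t^{0.05})$. Summing over dyadic ranges, a clash before step $\delta n$ has probability $O(\delta^{0.05})$.

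In any round but the initial one, a clash closes a cycle consisting of edges revealed in that round. So a clash after step $\delta n$ requires a round that has lasted at least $L$ steps. By \eqref{tail}, such a clash has probability $O_\delta(e^{-\gamma\delta^2L})=o(1)$. Let $\delta\to0$.
\end{proof}

\subsection{Completing the subgraph}

All live vertices now have states in $\cT$, and nothing is pending. From here on, a vertex that reaches state $(0,k)$ at once has its remaining half-edges labelled \lin. With this modified rule, a step creates pending half-edges only of the opposite label. By \eqref{free}, their expected number is at most $g(u)/\bar g+o(1)$ for an \lin-step and at most $g(s)/\bar g+o(1)$ for an \lout-step. Since $g$ is strictly log-concave,
\begin{equation}\label{logc}
g(u)g(s)/\bar g^2\le1-\Omega_\delta(1)\qquad\text{whenever }w\ge\delta .
\end{equation}
Thus, while $w\ge\delta$, the length of a round has an exponential tail, and a round contains a clash with probability $n^{-1+o(1)}$.

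For a live vertex in state $(i,j)$ put $f=k-i$ and $h=j-f$, so that $f,h\ge1$. The sum of $f$ over the live vertices has the same parity as $k$ times the number of vertices which are live or have $k$ labels \lin. If this sum is odd, take a vertex in state $(0,k+1)$, label its remaining half-edges \lout, and run one modified round. Whp there is no clash, and the sum becomes even.

Let $R$ be the graph of unrevealed edges on the live vertices. It has girth more than $L$. It remains to show that whp $R$ has an $f$-factor, because such a factor together with the edges labelled \lin\ is a $k$-regular graph. Call a path in $R$ a \emph{chain} if its interior vertices alternately satisfy $f=1$ and $h=1$. We allow its two ends to coincide.

\begin{claim}\label{resid}
There is $\eps_1>0$, and for every $\eps>0$ there is $\gamma>0$, such that whp:
\begin{enumerate}
\item[(i)] every cut of $R$ with at least $\eps n$ vertices on each side has at least $\gamma n$ edges, and $R$ cannot be made bipartite by deleting $\gamma n$ edges;
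\item[(ii)] no subgraph with at most $\eps_1n$ edges consists of $z$ vertices joined by $z+r$ internally disjoint chains, where $r\ge1$ and $z\le7r$;
\item[(iii)] $R$ is connected.
\end{enumerate}
\end{claim}

\begin{proof}
(i) By \eqref{switch}, probabilities for $R$ are at most $e^{o(n)}$ times those for a uniform pairing. A cut with $\alpha M$ half-edges on one side has fewer than $\gamma n$ edges with probability at most $(\alpha^\alpha(1-\alpha)^{1-\alpha})^{M/2}e^{o_\gamma(1)n}$. The sum over all such cuts is at most
\[
e^{o_\gamma(1)n}\prod_x\big(\alpha^{d(x)/2}+(1-\alpha)^{d(x)/2}\big).
\]
This is exponentially small, since all degrees are at least $2$ and $\Omega(n)$ of them are at least $3$. Similarly, the expected number of nearly proper $2$-colourings is at most $2^{|V(R)|-M/2}e^{o_\gamma(1)n}$.

(ii) The sums of $d(x)(d(x)-1)/M$ over the vertices with $f=1$ and over those with $h=1$ are $g(u)/\bar g+o(1)$ and $g(s)/\bar g+o(1)$. By \eqref{switch} and \eqref{logc}, for small $\eps_1$ each chain between two specified half-edges contributes a factor $O(1/n)$ to the first moment. The expected number of subgraphs with given $z$ and $r$ is therefore at most
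\[
\frac1{z!}\Big(\sum_x2^{d(x)}\Big)^z(2z+2r)^{z+r}(C/n)^{z+r}\le(C'r/n)^r .
\]
The sum over $z\le7r$ and $1\le r\le\eps_1n$ is $o(1)$.

(iii) By (i), a second component would have $o(n)$ edges. By (ii) it would be a cycle. Its length would exceed $L$ and its vertices would have $f=h=1$. By \eqref{logc}, the expected number of such cycles is $o(1)$.
\end{proof}

Tutte's theorem \cite{Tutte} states that $R$ has an $f$-factor if and only if, for all disjoint vertex sets $S$ and $T$,
\[
D(S,T)=f(S)+h(T)-e(S,T)-q(S,T)\ge0 .
\]
Here $q(S,T)$ counts the components $C$ of $R-S-T$ for which $f(C)+e(C,T)$ is odd. Moreover $D(S,T)$ has the parity of $f(V(R))$, so it is even.

Suppose that there is no $f$-factor. Choose $S,T$ to minimise $D$, and subject to this to maximise $|S\cup T|$. Let $U$ be the set of the other vertices. If some $x\in U$ had $e(x,T)\ge f(x)$, then moving it to $S$ would increase $D$ by at most $1$, and hence not at all. So $e(x,T)<f(x)$, and similarly $e(x,S)<h(x)$. Thus $R[U]$ has minimum degree at least $2$. Each of its components contains a cycle, and so $q(S,T)\le n/L$.

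\paragraph{Small pairs.}
Suppose that $|S\cup T|\le\eps n$, where $\eps$ is a small constant. Let $\cC$ be the family of components of $R[U]$ other than the largest. Then
\[
e(S,T)+|\cC|\ge f(S)+h(T)+1 .
\]
Let $F$ be the graph on $S\cup T\cup\bigcup\cC$ formed by the $S$--$T$ edges and all the edges meeting $\bigcup\cC$. By Claim \ref{resid}(i) and tameness, $F$ has at most $\eps_1n$ edges. Some component of $F$ satisfies the displayed inequality on its own, and we restrict $F,S,T,\cC$ to that component.

For $C\in\cC$, let $x_C$ be the number of edges meeting $C$ minus $|C|$. Since $R$ is connected, $x_C\ge1$. The excess $r=e(F)-|V(F)|$ satisfies
\[
r\ge1+\sum_S(f-1)+\sum_T(h-1)+\sum_{\cC}(x_C-1).
\]
Also $|\cC|\le r+1$, because the members of $\cC$ contain disjoint cycles. Hence $\sum x_C\le2r$.

Mark the vertices of $S$ with $f>1$ and those of $T$ with $h>1$; there are at most $r$. Mark the vertices of degree at least $3$ in $\bigcup\cC$; there are at most $\sum2x_C\le4r$. Mark the vertices of degree at least $3$ in the $2$-core of $F$; there are at most $2r$. An unmarked vertex of $C\in\cC$ has $f=h=1$ and has both its neighbours in $C$. So the $2$-core of $F$ consists of at most $7r$ marked vertices joined by chains. This contradicts Claim \ref{resid}(ii).

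\paragraph{Large pairs.}
Suppose that $|S\cup T|>\eps n$. Let $B$ be the set of edges that meet $S\cup T$ but do not join $S$ to $T$. Then $|B|\ge\gamma n$ for a constant $\gamma>0$. This follows from Claim \ref{resid}(i), using its second part if $U$ is very small and its first part otherwise.

Run an auxiliary labelling of $R$ with the modified rule. Start each round by giving a uniformly random label to a uniformly random unpaired half-edge, which counts as a trial with $q=1/M$. Treat clashing edges as unlabelled, and stop when $w<\delta$. Each vertex gets at most $f$ edges labelled \lin\ and at most $h$ edges labelled \lout. By Lemma \ref{poisson}, \eqref{free} and \eqref{logc}, whp only $O(\delta^2n)$ edges remain unlabelled.

Call an edge of $B$ \emph{wasted} if it meets $S$ and is labelled \lin, or meets $T$ and is labelled \lout. There is $\gamma'>0$, independent of $\delta$, such that whp the first $\gamma'n$ rounds reveal at most $\gamma n/2$ edges. The random choices that start the rounds are independent of $R$. So, given $R$ and the past, each of these rounds starts with an edge of $B$ and a wasteful label with probability $\Omega(\gamma)$. Whp there are therefore $\Omega(\gamma\gamma'n)$ wasted edges. Counting the labels \lin\ at $S$ and the labels \lout\ at $T$, we get
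\[
f(S)+h(T)\ge e(S,T)+\Omega(\gamma\gamma'n)-O(\delta^2n).
\]
For small $\delta$ this gives $D(S,T)>0$, since $q(S,T)=o(n)$. This contradiction proves Proposition \ref{core}. \qed

\section{Proof of the main theorem}\label{sec:window}

For $k\ge4$, Theorem \ref{window} follows from Corollary \ref{normal}. So let $k=3$, and return to the notation of Section \ref{pre3}. Let $T=T(\emptyset)$ be the clipped hitting time for containing a cubic subgraph.

\begin{prop}\label{variance}
If $np\to c>c_3$, then ${\rm Var}\,T=O(n)$.
\end{prop}

\begin{proof}
Let $T^S\ge T$ be the same hitting time for the graphs $G_t-S$, and put $V=\Ex(T^{\{1\}}-T)^2$. Apply the Efron--Stein inequality, with one variable for the edges from each vertex to the earlier ones. It gives
\[
{\rm Var}\,T\le\sum_{v<n+W}\Ex(T^{\{v\}}-T)^2\le(n+W)V .
\]
For the last step, let $t\le t'$, and consider the event that $G_t$ has a cubic subgraph while $G_{t'}-v$ has none. It is empty for $v>t$, and its probability is the same for all $v\le t$.

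Suppose that $V\to\infty$ along a subsequence. Write $\rho=\rho_+$, and put
\[
f(j)=\sum_{t\in\cW}\Ex\big[(T-t)_+\,;\ [j]\text{ is critical in }G_t\big]=\Ex\binom{(T-T([j]))_++1}{2}.
\]
Thus $f(0)=0$. We use three observations.
\begin{itemize}
\item The weight $(T-t)_+$ is invariant under permutations of $[t]$. So in the $t$th term $[j]$ may be replaced by a random $j$-subset of $[t]$.
\item Deleting $O(1)$ vertices can only increase the weight, and it leaves a copy of $\mathbb G$ with $\cW$ shifted by $O(1)$. The shift changes $f(j)$ by $O(1+\sqrt{f(j)})$.
\item By Lemma \ref{absorb} and the Cauchy--Schwarz inequality, the times at which $G_t$ is not flexible for $I=[j]$ contribute $O(\sqrt{f(j)})$ to $f(j)$.
\end{itemize}

\emph{Step 1: $f$ has order $V$.} If $G_t$ has a cubic subgraph and $G_t-1$ does not, then three neighbours of vertex $1$ form a critical set in $G_t-1$. A union bound gives $V=O(f(3)+1)$.

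In the other direction, the triangle inequality gives $\|T^{[R]}-T\|_2\le R\sqrt V+O_R(1)$. Hence
\begin{equation}\label{many}
\sum_{t\in\cW}\Ex\big[(T^{[R]}-t)_+\,;\ G_t\text{ has a cubic subgraph}\big]\le(\tfrac12+o(1))R^2V .
\end{equation}
With probability $\Omega_R(1)$, each vertex of $[R]$ has exactly three neighbours in $G_t-[R]$. If these $3R$ vertices form a critical set there, then $G_t$ has a cubic subgraph. So $f(3R)=O_R(V)$. By the third observation, $f(j+1)\ge\frac\rho2f(j)-O(\sqrt{f(j)})$. Hence $f(j)=O_j(V)$ for all $j$. Passing to a further subsequence, we may assume that
\[
\frac{f(j)}{\rho^jV}\to\phi_j\quad\text{for all }j,\qquad\text{where }\phi_0=0\text{ and }\phi_3>0 .
\]

\emph{Step 2: nearby vertices are negligible.} Fix $l$, and consider the event that some witness for $[j]$ contains a path of length at most $l$ between two vertices of $[j]$. We show that it contributes $o(V)$ to $f(j)$.

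Take a shortest such path $P$. Each of its vertices has one more neighbour in the witness. Outside an event of probability $O(n^{-2})$, these neighbours are distinct and lie outside $P\cup[j]$. Together with $[j]\setminus P$ they form a critical set in $G_t-P$. The expected number of such paths with attached neighbours is $O(1/n)$, and their edges are independent of $\mathbb G-P$. So the contribution is $O(V/n+W^2/n^2)=o(V)$.

\emph{Step 3: $\phi_{3r}=O(r^2)$.} Let $U$ be the set of vertices of $G_t-[R]$ whose ball of radius $l$ contains a cycle, or contains a complete binary tree of depth $l$ rooted at its centre. Given $\eps>0$, for large $l$ wvhp $\rho-\eps\le|U|/n\le\rho+\eps$. Apart from the sets dealt with in Step 2, every critical set lies in $U$.

Take $R=Cr$, with $C$ depending only on $c$, so that with probability at least $1/2$ at least $r$ vertices of $[R]$ have exactly three neighbours in $U$. The first $r$ of them give independent uniform triples in $U$. By \eqref{many},
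\[
\tfrac12(\rho+\eps)^{-3r}f(3r)\le(\tfrac12+o(1))R^2V .
\]
Letting $\eps\to0$, we get $\phi_{3r}\le C^2r^2$.

\emph{Step 4: the recursion.} Let $j\ge1$, and suppose that $[j]$ is critical in $G_t$. By Step 2 we may assume that the two neighbours $x,x'$ of vertex $j$ in a witness lie outside $[j]$. Then $I=[j-1]\cup\{x,x'\}$ is critical in $G_t-j$. There are two cases.

Suppose first that $j$ has no neighbour $x''\notin I$ for which $I\cup\{x''\}$ is critical in $G_t-j$. Take a union bound over $\{x,x'\}$ and apply Lemma \ref{absorb} to $\mathbb G-j$, with $\eps$ arbitrarily small. This case contributes at most $\frac12c^2e^{-c\rho}f(j+1)+o(V)$.

Otherwise $[j-1]$ has a witness in $G_t$ which contains $j$. A vertex of such a witness is within distance $l$ of $[j-1]$, or has a cycle in its ball of radius $l$, or is the centre of a cubic tree of depth $l$. For large $l$, wvhp there are at most $(\psi_3(\lambda_+)+\eps)n$ such vertices. By symmetry, this case contributes at most $\psi_3(\lambda_+)f(j-1)+o(V)$.

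Since $\rho=\psi_2(\lambda_+)$, we obtain
\[
\phi_j\le(1-\theta)\phi_{j-1}+\theta\phi_{j+1},\qquad\theta=\frac{\pi_2(\lambda_+)}{\psi_2(\lambda_+)}=\frac{\ell(\lambda_+)}2<\frac12 .
\]
Thus $\phi_{j+1}-\phi_j\ge\frac{1-\theta}{\theta}(\phi_j-\phi_{j-1})$. As $\phi_3>\phi_0$, the sequence $\phi_j$ grows exponentially. This contradicts Step 3, so $V=O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{window} for $k=3$]
By \cite{BKV} there are constants $c_3<c_-<c_+$ such that $[p_\eps,p_{1-\eps}]\subseteq[c_-/n,c_+/n]$ for large $n$. In this range the Cauchy--Schwarz inequality gives $\partial_p\mu\le\big(\binom n2/(p(1-p))\big)^{1/2}=O(n^{3/2})$. This proves the lower bound.

By compactness, Proposition \ref{variance} holds uniformly in the same range. We have $\Pr[T\le t]=\mu(t,p)$ for $t\in\cW$. So Chebyshev's inequality provides an integer $h=O_\eps(\sqrt n)$ such that
\begin{equation}\label{jump}
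\mu(n+h,p)-\mu(n-h,p)\ge\tfrac12\qquad\text{for all }p\in[p_\eps,p_{1-\eps}].
\end{equation}

It remains to compare adding vertices with adding edges. Let $a_d$ be the probability that $G_{t+1}$ has a cubic subgraph, given that its last vertex has degree $d$. Then $a_d$ is non-decreasing, and
\begin{align*}
\mu(t+1,p)-\mu(t,p)&=\sum_d(a_{d+1}-a_d)\Pr[{\rm Bin}(t,p)>d],\\
\partial_p\mu(t+1,p)&=\binom{t+1}2\sum_d(a_{d+1}-a_d)\Pr[{\rm Bin}(t-1,p)=d].
\end{align*}
The second identity is the Margulis--Russo formula. Now
\[
\Pr[{\rm Bin}(t,p)>d]\le\binom t{d+1}p^{d+1}\le tp(1-p)^{-t}\Pr[{\rm Bin}(t-1,p)=d].
\]
Hence $\mu(t+1,p)-\mu(t,p)\le Cn^{-2}\partial_p\mu(t+1,p)$. Sum this over $n-h\le t<n+h$ and integrate over $[p_\eps,p_{1-\eps}]$. By \eqref{jump},
\[
\tfrac12(p_{1-\eps}-p_\eps)\le2h\cdot Cn^{-2}=O_\eps(n^{-3/2}).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Anastos} M. Anastos, On a $k$-matching algorithm and finding $k$-factors in random graphs with minimum degree $k+1$ in linear time, arXiv:2107.03523.
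\bibitem{BKV} B. Bollob\'as, J. H. Kim and J. Verstra\"ete, Regular subgraphs of random graphs, \emph{Random Structures Algorithms} 29 (2006), 1--13.
\bibitem{BR} B. Bollob\'as and O. Riordan, An old approach to the giant component problem, \emph{J. Combin. Theory Ser. B} 113 (2015), 236--260.
\bibitem{Carenini} G. Carenini, Electronic Colloquium on Computational Complexity, report TR26-229 (2026).
\bibitem{CM} S. O. Chan and M. Molloy, $(k+1)$-cores have $k$-factors, \emph{Combin. Probab. Comput.} 21 (2012), 882--896.
\bibitem{CCKS} A. Coja-Oghlan, O. Cooley, M. Kang and K. Skubch, Core forging and local limit theorems for the $k$-core of random graphs, \emph{J. Combin. Theory Ser. B} 137 (2019), 178--231.
\bibitem{CP} A. Coja-Oghlan and W. Perkins, Bethe states of random factor graphs, arXiv:1709.03827.
\bibitem{Friedgut} E. Friedgut, Sharp thresholds of graph properties, and the $k$-sat problem, \emph{J. Amer. Math. Soc.} 12 (1999), 1017--1054.
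\bibitem{FP} A. Frieze and B. Pittel, Perfect matchings in random graphs with prescribed minimal degree, in \emph{Mathematics and Computer Science III}, Birkh\"auser (2004), 95--132.
\bibitem{Gamarnik} D. Gamarnik, The satisfiability conjecture for random $k$-SAT formulas. Human-friendly exposition of the recent OpenAI resolution, arXiv:2611.10139.
\bibitem{JL} S. Janson and M. J. Luczak, Asymptotic normality of the $k$-core in random graphs, \emph{Ann. Appl. Probab.} 18 (2008), 1085--1137.
\bibitem{KS} R. M. Karp and M. Sipser, Maximum matchings in sparse random graphs, \emph{Proc. 22nd FOCS} (1981), 364--375.
\bibitem{Letzter} S. Letzter, The property of having a $k$-regular subgraph has a sharp threshold, \emph{Random Structures Algorithms} 42 (2013), 509--519.
\bibitem{MMP} D. Mitsche, M. Molloy and P. Pra\l at, $k$-regular subgraphs near the $k$-core threshold of a random graph, arXiv:1804.04173.
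\bibitem{Montanari} A. Montanari, Estimating random variables from random sparse observations, \emph{European Trans. Telecommun.} 19 (2008), 385--403.
\bibitem{NP} A. Nachmias and Y. Peres, The critical random graph, with martingales, arXiv:math/0512201.
\bibitem{OpenAI} OpenAI, Variance of the random $k$-SAT hitting time, and Linear variance of the random 3-SAT hitting time, preprints (2026), github.com/openai/math.
\bibitem{PSW} B. Pittel, J. Spencer and N. Wormald, Sudden emergence of a giant $k$-core in a random graph, \emph{J. Combin. Theory Ser. B} 67 (1996), 111--151.
\bibitem{PVW} P. Pra\l at, J. Verstra\"ete and N. Wormald, On the threshold for $k$-regular subgraphs of random graphs, \emph{Combinatorica} 31 (2011), 565--581.
\bibitem{PW} M. Pretti and M. Weigt, Sudden emergence of $q$-regular subgraphs in random graphs, \emph{Europhys. Lett.} 75 (2006), 8--14.
\bibitem{Tutte} W. T. Tutte, The factors of graphs, \emph{Canad. J. Math.} 4 (1952), 314--328.
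\end{thebibliography}

\end{document}
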